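# The strong unstable flow of an analytic Anosov diffeomorphism of $\mathbb T^3$ is standard only if it is linear

Claude

*Autonomous unpublished manuscript*

**Abstract.** An Anosov diffeomorphism of $\mathbb T^3$ with expanding center has a one-dimensional strong unstable foliation. Motion along its leaves is a zero entropy flow analogous to the horocycle flow. For a real-analytic diffeomorphism we prove that this flow is standard (zero entropy loosely Bernoulli) if and only if the stable and strong unstable bundles are jointly integrable, in which case it is conjugate to a linear flow. Among $C^\infty$ diffeomorphisms the flow is non-standard on an open and dense set, and every Kakutani class is meagre.

## 1. Introduction

An ergodic flow is *standard* if it is Kakutani equivalent to an irrational linear flow on $\mathbb T^2$. The notion goes back to Katok [K] and Feldman [F]; see also [ORW]. Smooth flows on surfaces are standard, so a non-standard flow needs at least three dimensions. Three-dimensional examples are known from approximation constructions [B], [GK], but the natural examples have been larger. Ratner showed that the horocycle flow is standard [R1] and that its square, in dimension six, is not [R2]. Kanigowski and Wei [KW] reached dimension four with products of Kochergin flows, and suggested that these should give uncountably many Kakutani classes. The standard unipotent flows on quotients of semisimple groups were determined in [KVW], and the others are rigid under time change [LW].

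Here we exhibit a natural class of non-standard flows in dimension three. Let $\mathcal A$ be the open set of $C^\infty$ diffeomorphisms of $\mathbb T^3$ with an invariant dominated splitting into lines $E^s\oplus E^c\oplus E^u$, where $E^s$ is uniformly contracted and $E^c\oplus E^u$ is uniformly expanded. The *strong unstable flow* of $f\in\mathcal A$ moves points along the foliation $W^u$ tangent to $E^u$. Like the horocycle flow, it has no fixed points, has zero entropy, and is renormalized by a hyperbolic system. When $f$ is linear it is a linear flow. Our main result says that, for analytic $f$, it is standard only when it is linear in disguise.

**Theorem 1.1.** *Let $f\in\mathcal A$ be real-analytic. If $E^s$ and $E^u$ are jointly integrable, the strong unstable flow is conjugate to a linear flow, hence standard. Otherwise it is non-standard with respect to every ergodic invariant measure.*

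By Gan and Shi [GS], joint integrability holds exactly when all periodic points have the center exponent of the linear part of $f$. So one periodic orbit can certify non-standardness. For example, take the volume preserving maps
$$f_\varepsilon(x)=L\big(x+\varepsilon\sin(2\pi x_1)e_2\big),\qquad L=\begin{pmatrix}2&1&0\\1&2&1\\0&1&1\end{pmatrix}.$$
The eigenvectors of the symmetric matrix $L$ have no zero coordinate, so the center multiplier at $0$ changes to first order in $\varepsilon$. Hence the flow of $f_\varepsilon$ is non-standard for all small $\varepsilon\neq0$.

**Theorem 1.2.** *Give $\mathcal A$ the $C^\infty$ topology.*

*(a) If $E^s\oplus E^u$ is not $C^\infty$ along the leaves of $W^u$, then the strong unstable flow is non-standard for every ergodic invariant measure. Such $f$ form an open and dense subset of $\mathcal A$.*

*(b) For an ergodic flow $T$, let $\mathcal K_T$ be the set of $f$ whose strong unstable flow, with some invariant measure, is Kakutani equivalent to a factor of $T$. Then $\mathcal K_T$ is meagre. Moreover, every nonempty open subset of $\mathcal A$ contains a smooth path that meets each $\mathcal K_T$ in at most countably many points.*

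*The same holds among the volume preserving elements of $\mathcal A$.*

Thus non-standardness is stable under perturbation, and every open set yields continuum many Kakutani classes. These flows have smooth orbits but in general are only Hölder transversally. We do not obtain the full dichotomy of Theorem 1.1 for $C^\infty$ maps.

Several ideas are borrowed. The summation over scales follows [R2] and [KW]. Templates were introduced by Tsujii and Zhang [TZ]. Eskin, Potrie and Zhang [EPZ] used higher order templates to obtain quantitative non-integrability for most pairs of leaves, whereas we need it for every pair. Minimality of $W^u$ has been announced by Avila, Crovisier, Eskin, Potrie, Wilkinson and Zhang (see [ACW]). We do not use it. We prove the weaker Lemma 2.3, following the idea of [ACW] that crossing leaves produce center arcs. The separability argument for (b) is familiar from the rigidity theory of Connes and Popa.

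**Plan of the paper.** Section 2 contains definitions and four auxiliary lemmas. In Section 3 we deduce the theorems from Proposition 3.1, which says that matched orbits are close after renormalization. Section 4 reduces it to an escape estimate for pairs of arcs (Proposition 4.1). Section 5 proves that estimate when a template is not smooth, and Section 6 treats the remaining analytic case. The auxiliary lemmas are proved in the Appendix.

## 2. Basic definitions

### 2.1. Standardness and matchings

Let $T$ be an ergodic flow on a standard probability space $(\Omega,P)$, and let $\varphi$ be a continuous flow on a compact metric space $X$.

**Definition 2.1.** A *Kakutani map* from $T$ to $\varphi$ is a measurable $\pi:\Omega\to X$ together with a positive $g\in L^1(P)$ such that, for every $r$ and almost every $\omega$,
$$\pi(T_r\omega)=\varphi_{\alpha(r)}\pi(\omega),\qquad \alpha(r)=\int_0^rg(T_{r'}\omega)\,dr'.$$

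Such a map exists if $\varphi$, with some invariant measure, is Kakutani equivalent to a factor of $T$.

**Definition 2.2.** A *$\delta$-matching* of $z,z'\in X$ on $[0,N]$ is a measurable set $E\subset[0,N]$ with a nondecreasing map $t\mapsto t'$ from $E$ to $[0,N]$ such that $\operatorname{dist}(\varphi_tz,\varphi_{t'}z')\le\delta$. It is *good* if $|E|\ge N/2$.

Let $(\pi,g)$ and $(\pi',g')$ be Kakutani maps, and suppose $\alpha(R),\alpha'(R)\le N$. For almost every such $\omega$, the map $\alpha'\circ\alpha^{-1}$ gives a $\delta$-matching of $\pi\omega$ and $\pi'\omega$ with
$$|E|=\int_0^R\big(g\cdot\mathbf 1_{\{\operatorname{dist}(\pi,\pi')\le\delta\}}\big)(T_r\omega)\,dr.\tag{2.1}$$

### 2.2. Flows under consideration

Let $f\in\mathcal A$ have linear part $L$. We use the following facts from [P] and [GS, Section 2].

- $L$ has real eigenvalues $|\mu_s|<1<|\mu_c|<|\mu_u|$, and its eigenlines are dense in $\mathbb T^3$.
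- There is a homeomorphism $h$, homotopic to the identity, with $hf=Lh$. It maps $W^s,W^c,W^{cs},W^{cu}$ to the corresponding linear foliations.
- In $\mathbb R^3$, each leaf of $W^u$ meets each leaf of $W^{cs}$ exactly once.

A lift of $h$ and an eigenbasis of $L$ give continuous *linear coordinates* $(x^u,x^c,x^s)$ on $\mathbb R^3$. In them $f$ is diagonal, $\mathbb Z^3$ acts by translations, and every strong unstable leaf is a graph
$$x^c=G(x^u),\qquad x^s=\text{const}.$$
Let $\varphi_t$ be the flow along these leaves that increases $x^u$ at unit rate. The sign of $x^u$ is arbitrary. Other continuous parametrizations of the oriented leaves give special flows over the same return map, so this choice does not affect Kakutani classes.

Passing to an iterate of $f$ changes neither $\varphi$ nor the splitting. Except when perturbing $f$, we assume that the eigenvalues are positive, and that $f$ contracts $E^s$ and expands $E^c\oplus E^u$ by a factor of at least $100$ in the flat metric. With $\mu=\mu_u$,
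$$f\circ\varphi_t=\varphi_{\mu t}\circ f.\tag{2.2}$$
This has two consequences.

- $G$ grows sublinearly: $|G(t)-G(t')|\le C(1+|t-t'|)^{\log\mu_c/\log\mu}$.
- The maps $\varphi_t$, $|t|\le1$, are uniformly Hölder, because $h^{\pm1}$ and the holonomies of $W^u$ are. By (2.2) the Hölder constant of $\varphi_t$ grows polynomially in $t$. So $\varphi$ has zero topological entropy.

A leaf with constant $G$ is dense. If one exists, then $\varphi$ is a linear flow in linear coordinates. By [GS, Section 5] this is equivalent to joint integrability of $E^s$ and $E^u$. We then call $f$ *integrable*.

### 2.3. Notation

We work with a smooth family $f_a\in\mathcal A$, $a\in I$, where $I$ is a point or a compact interval. Put $X=\mathbb T^3\times I$ and $F(x,a)=(f_ax,a)$. We write $\varphi$ also for the resulting flow on $X$. A constant $A\ge2$ bounds the first two derivatives of $F^{\pm1}$, and is enlarged when convenient. An *arc* is a strong unstable arc unless stated otherwise.

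The conjugacy from $f_a$ to $f_{a'}$ is $C^1$ in $a'$ as a map into $C^0$ [LMM]. Let $Y$ be its derivative at $a'=a$. If $\partial_af_a=V\circ f_a$, then $Y=Y(f_a,V)$ is the unique continuous solution of
$$Y=V+(f_a)_*Y.$$
We call $Y$ *smooth along $W^u$* if it is a $C^\infty$ section of $T\mathbb T^3/E^u$ over every leaf.

### 2.4. Charts and templates

A family of $C^\infty$ charts $(u,v,s)$, one centered at each $x\in\mathbb T^3$, has *order $K$* if the following hold.

- The charts are defined for $|u|<1$ and uniformly small $v,s$. They are bounded and continuous in $x$ in the $C^\infty$ topology, as are their inverses.
- The set $\{v=s=0\}$ is an arc, called the *plaque* of $x$, and $\{s=0\}$ lies in $W^{cu}(x)$.
- $v=O(s^K)$ along the stable leaves through the plaque.

The *template* is the continuous function $b_x$ defined by
$$v=b_x(u)s^K+O(s^{K+1})\quad\text{on the stable leaf through }(u,0,0).$$

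Charts of order one exist by the stable manifold theorem. We take the plaques short, with $u$ nearly proportional to arc length. The order one template is smooth exactly where $E^s\oplus E^u$ is smooth along $W^u$. If a template is smooth with uniform bounds, then replacing $v$ by $v-b_x(u)s^K$ gives charts of order $K+1$.

For analytic $f$, the local manifolds $W^s,W^u,W^{cu}$ are uniformly analytic, by the graph transform in the complex domain (cf. [L]). We then take the order one charts holomorphic and uniformly bounded for complex $|u|<1$ and small $v,s$.

In charts of order $K$, any smooth function that is $O(s^K)$ along the stable leaves through the plaque can be written as
$$M_1v+M_2s^K.\tag{2.3}$$
Indeed, modulo $v$ it is a function of $(u,s)$, and its Taylor coefficients in $s$ of order less than $K$ vanish by induction. The functions $M_i$ inherit uniform bounds, and are holomorphic if the data are.

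Let $(u^-,v^-,s^-)$ be the chart of $x^-=f^{-1}x$ composed with $f^{-1}$. Then $v^-=M_1v+M_2s^K$ and $s^-=\iota s$, with $M_1$ and $\iota$ bounded away from zero. On the plaque, $u^-=p(u)$ with $|p'|\le1/16$. Comparing coefficients of $s^K$ along a stable leaf gives
$$b_x=M\cdot(b_{x^-}\circ p)+\eta,\qquad M=\iota^K/M_1,\quad \eta=-M_2/M_1.\tag{2.4}$$

We also use a standard inequality. Suppose $\xi=M\cdot(\xi_-\circ p)+\eta$ on intervals of length bounded above and below, where $|p'|\le1/2$, $\|M\|\le B$, and all derivatives of $M,p$ are uniformly bounded. Here $\|\cdot\|$ is the supremum norm. The chain rule and interpolation of intermediate derivatives give
$$\|\xi^{(k)}\|\le2^{1-k}B\|\xi_-^{(k)}\|+C_k\|\xi_-\|+\|\eta^{(k)}\|.\tag{2.5}$$

### 2.5. Auxiliary lemmas

**Lemma 2.3.** *Let $S$ be a homeomorphism of a compact metric space $Q$. Every nonempty closed subset of $\mathbb T^3\times Q$ that is invariant under $f\times S$ and $\varphi_t\times\mathrm{id}$ contains a fiber $\mathbb T^3\times\{q\}$.*

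**Lemma 2.4.** *If two distinct strong unstable leaves in $\mathbb R^3$ have the same function $G$, then $f$ is integrable.*

**Lemma 2.5.**

*(a) A template that is smooth on one arc is smooth on all plaques, with uniform bounds. If $f$ and the charts are analytic, it is holomorphic and uniformly bounded on $|u|<1$.*

*(b) If the sum of $Y$ and a continuous section of $E^s$ is smooth modulo $E^u$ on one arc, then $Y$ is smooth along $W^u$.*

*(c) Smoothness of $E^s\oplus E^u$ along $W^u$ is a closed condition on $f$. So is smoothness of $Y(f,V)$ along $W^u$, for fixed $V$.*

**Lemma 2.6.** *For a dense set of $f$, the bundle $E^s\oplus E^u$ is not smooth along $W^u$. For every $f$ there is a divergence free $V$ such that $Y(f,V)$ is not smooth along $W^u$. Density also holds among volume preserving maps.*

## 3. Proof of Theorems 1.1 and 1.2

We consider three cases.

- **(I)** $I$ is a point, and $f$ has charts of some order $K$ whose template is smooth on no arc.
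- **(II)** $I$ is a point, and $f$ is analytic and not integrable.
- **(III)** $I$ is an interval, and for every $a\in I$ neither $E^s\oplus E^u$ nor $Y$ is smooth along $W^u$.

**Proposition 3.1.** *In each case there is $\delta>0$ with the following property. Let $d>0$, let $N$ be large in terms of $d$, and put $n=\lceil\log_\mu N\rceil$. If $z,z'\in X$ have a good $\delta$-matching on $[0,N]$, then for some $t,t'\in[0,N]$,*
$$\operatorname{dist}(F^{-n}\varphi_tz,F^{-n}\varphi_{t'}z')<d.\tag{3.1}$$

We first derive the theorems from it.

*Proof of Theorems 1.1 and 1.2(a).* The integrable case was noted in Section 2.2. Openness and density follow from Lemmas 2.5(c) and 2.6. By Lemma 2.5(a), it remains to exclude standardness in cases (I) and (II).

Suppose $(\pi,g)$ is a Kakutani map from a linear flow $T$ on $\mathbb T^2$ to $\varphi$. Changing the speed of $T$, assume $\int g=1$. Choose $R_k\to\infty$ with $T_{R_k}\to\mathrm{id}$, and put
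$$\pi'=\pi\circ T_{R_k},\qquad g'=g\circ T_{R_k},\qquad R=R_k/3,\qquad N=1.2R.$$
Then $\pi'\to\pi$ in measure. By the ergodic theorem and Markov's inequality, for large $k$ there is $\omega$ such that $\alpha(R),\alpha'(R)\le N$, the integral (2.1) is at least $N/2$, and $2N\le\alpha(R_k)\le3N$.

So $z=\pi\omega$ and $z'=\varphi_{\alpha(R_k)}z$ have a good $\delta$-matching. By (2.2), the two points in (3.1) differ by $\varphi_r$ for some $r\in[1/\mu,4]$. Since $\varphi$ has no periodic orbits, their distance is bounded below. This contradicts Proposition 3.1 for small $d$. ∎

*Proof of Theorem 1.2(b).* By Lemmas 2.5(c) and 2.6, every nonempty open set contains some $f$ for which there are $V$ and an interval $I$ such that the paths $f'_a=\exp(aV)\circ f'$ satisfy (III) for all $f'$ near $f$. Fix one of these paths.

Suppose that for uncountably many $a$ there is a Kakutani map $(\pi_a,g_a)$ from $T$ into $\mathbb T^3\times\{a\}$. The space of measurable maps $\Omega\to X$ is separable for convergence in measure. So some $a$ is a limit of other parameters $a'$ with $\pi_{a'}\to\pi_a$ and $\int g_{a'}\to\int g_a$. Fix $a'\ne a$ with
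$$\int_{\{\operatorname{dist}(\pi_a,\pi_{a'})\le\delta\}}g_a>0.9\int g_a,\qquad \int g_{a'}<1.1\int g_a.$$
By (2.1) and the ergodic theorem, typical points $\pi_a\omega,\pi_{a'}\omega$ have good $\delta$-matchings on $[0,N]$ for $N=1.2R\int g_a$ and all large $R$. Since $F$ preserves the parameter, (3.1) fails for $d=|a-a'|$. This contradiction proves the assertion about paths.

Now let $\mathcal K'_T\supset\mathcal K_T$ be the set of $f$ that admit a Kakutani map from $T$. The flow depends continuously on $f$, so the identity in Definition 2.1 is a closed condition on $(f,\pi,g)$. Hence $\mathcal K'_T$ is an analytic set and has the Baire property. If it were not meagre, it would be comeagre in some open set, where we choose $f,V$ as above. The map $(f',a)\mapsto f'_a$ is continuous and open. By the Kuratowski–Ulam theorem, one of our paths would meet $\mathcal K'_T$ in an uncountable set, which we have excluded.

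Since $V$ is divergence free, the argument also applies to volume preserving maps. ∎

## 4. Proof of Proposition 3.1

Given $\rho,d>0$ and $z,z'\in X$, let $Z_n(z,z',d)$ be the set of $t\in[0,1]$ for which some $t'\in[0,1]$ satisfies
$$\operatorname{dist}(\varphi_tz,\varphi_{t'}z')\ge d,\qquad \operatorname{dist}(F^i\varphi_tz,F^i\varphi_{t'}z')\le\rho\quad(0\le i\le n).$$
We call $t'$ a *partner* of $t$.

**Proposition 4.1.** *In each of the cases (I)–(III) there are $\rho,\delta_0>0$ with the following property. For every $d>0$ there are $C$ and $\theta<1$ such that*
$$|Z_n(z,z',d)|\le C\theta^n$$
*for all $n$ and all $z,z'$ whose parameters differ by at most $\delta_0$.*

**Sketch of the reduction.** We sort matched pairs by the number of backward iterates needed to separate them. Proposition 4.1 makes the share of each class summable. So a good matching must contain pairs that are still close at the largest scale.

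*Proof of Proposition 3.1.* Take a $\delta$-matching with $\delta\le\min(\rho,\delta_0)$, and suppose (3.1) fails for all $t,t'$. For $t\in E$, let $j(t)$ be the largest $j\le n$ such that
$$\operatorname{dist}(F^{-l}\varphi_tz,F^{-l}\varphi_{t'}z')\le\rho\qquad(0\le l\le j).$$

If $j(t)=j<n$, then $A^{j+1}\delta>\rho$, and the distance at time $-j$ is at least $\rho/A$. Divide $[0,N]^2$ into squares of side $\mu^j$. The monotone graph of the matching meets at most $4N/\mu^j$ of them. By (2.2), $F^{-j}$ turns the sides of each square into orbit segments of length one. Proposition 4.1, with $\rho/A$ in place of $d$, therefore gives
$$|\{t\in E:j(t)=j\}|\le 4CN\theta^j.$$
Here $C,\theta$ do not depend on $d$ or $\delta$. Fix $\delta$ so small that the sum over all $j$ with $A^{j+1}\delta>\rho$ is at most $N/8$.

If $j(t)=n$, the distance at time $-n$ is at least $d$. These $t$ have measure at most $C_d\theta_d^n\mu^n$, which is less than $N/8$ for large $N$. Thus $|E|<N/4$, and the matching is not good. ∎

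## 5. Proof of Proposition 4.1 in cases (I) and (III)

**Sketch of the proof.** We follow a short piece of one arc under iteration and measure its displacement from the other arc. At a definite proportion of times, the displacement divided by its size has bounded derivatives of all orders. If points of $Z_n$ filled the piece at such times, the displacement would converge to a smooth formula for the template. So $Z_n$ has holes at a definite proportion of scales.

Use charts of order $K$ in case (I), and of order one in case (III). Choose $\rho$ small relative to the charts and to the expansivity constants of the $f_a$. We may rescale time so that orbit segments of length one have arc length at most $\rho$. The original statement then follows by subdividing both arcs. Write $Z=Z_n(z,z',d)$, and let $a,a'$ be the parameters of $z,z'$. We may assume $n$ is large in terms of $d$.

### 5.1. Displacements

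Choose nested partitions of $[0,1]$ whose intervals of level $i$ have lengths in $[\mu^{-i}/2,\mu^{-i}]$. Let $J$ be an interval of level $i\le n$ that meets $Z$. Let $\gamma_J$ be the arc $F^i\varphi_Jz$, parametrized by arc length. Its length is bounded below. Choose a point of $J\cap Z$ with partner $t'$, and put $z_J=F^i\varphi_{t'}z'$.

The $i$-th images of the partners of all points of $J\cap Z$ lie on the plaque of $z_J$. Indeed, the images of two such partners stay within $3\rho$ of each other at all times up to $i$. By induction their distance along the leaf stays below $6\rho$.

In the chart of $z_J$ put
$$\Xi=(v,s^K)\ \text{ in case (I)},\qquad \Xi=(v,s,a-a')\ \text{ in case (III)},$$
and let $\Delta_J=\Xi\circ\gamma_J$. Let $J^-$ be the parent of $J$. The vector $\Xi$ at $z_J$ and the vector $\Xi\circ F^{-1}$ at $z_{J^-}$ are smooth matrix multiples of each other. This follows from (2.3) in case (I). In case (III) it holds because both are regular systems of equations for the same arc in $X$. So, for some $B\ge2$,
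$$\Delta_J=M_J\cdot(\Delta_{J^-}\circ p_J),\qquad \|M_J\|\le B,\qquad |\Delta_J|\ge B^{-1}|\Delta_{J^-}\circ p_J|.\tag{5.1}$$
Here $p_J$ represents $F^{-1}$, $|p_J'|\le1/2$, and all derivatives of $M_J,p_J$ are uniformly bounded.

Let $J_0\supset\dots\supset J_i=J$ be the ancestors of $J$, and put $w_l=B^{3l}\|\Delta_{J_l}\|$. Call $J$ *regular* if
$$w_i\ge\max(1,w_0,\dots,w_{i-1}).$$
For regular $J$, iterate (2.5) with $k$ so large that $2^{1-k}B\le B^{-3}/2$. The resulting series is geometric. Interpolating for smaller $k$, we obtain
$$\|\Delta_J^{(k)}\|\le C_k\|\Delta_J\|\qquad\text{for all }k.\tag{5.2}$$

Put $m=\lfloor\kappa n\rfloor$, where $(2B^3)^\kappa=2^{3/4}$. If $J$ is regular of level $i\le m$, then $\|\Delta_J\|\ge B^{-3i}$, and so
$$2^{-(n-i)}\le2^{-n/4}\|\Delta_J\|.\tag{5.3}$$

Regular levels are frequent. For $t\in Z$, the point $\varphi_tz$ is at distance at least $c(d)>0$ from the plaque of $z_{J_0}$. Otherwise a limit would give two distinct points of one plaque whose forward orbits stay $\rho$-close. By (5.1), along the intervals containing $t$ we have $w_m\ge c'(d)B^{2m}$. Also $w_{l+1}\le B^4w_l$, and the running maximum of $1,w_0,w_1,\dots$ increases only at regular levels. Hence
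$$t\text{ lies in at least }m/2-C(d)\text{ regular intervals of level at most }m.\tag{5.4}$$

### 5.2. Holes

**Claim.** *There are $\eta,\delta_0>0$ and $i_0$, independent of $d$, with the following property. If $|a-a'|\le\delta_0$ and $J$ is regular of level $i\in[i_0,m]$, then $J$ contains an interval of length $\eta|J|$ disjoint from $Z$.*

*Proof.* Suppose not. Then there is a sequence of regular $J$, with $i\to\infty$ and $a-a'\to0$, in which $Z$ becomes dense in $J$. By (5.2) we may assume that $z_J$ converges, that $\gamma_J$ converges to an arc $\gamma$, and that $\Delta_J/\|\Delta_J\|$ converges in $C^\infty$ to a smooth function $\xi\not\equiv0$.

Let $y\in\gamma_J$ be the image of a point of $J\cap Z$, and let $y'$ be the image of its partner. Their orbits are $\rho$-close for $i$ steps in the past and $n-i$ steps in the future. By expansivity, $\operatorname{dist}(y,y')\to0$ uniformly. In particular, $\gamma$ lies in the limiting plaque.

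In case (I), local product structure puts $y$ within $O(2^{-(n-i)})$ of the local stable leaf of $y'$. Therefore at $y$ we have
$$v=b\,s^K+o(|s|^K)+O(2^{-(n-i)}),$$
with $b$ evaluated at $y'$. Divide by $\|\Delta_J\|$ and use (5.3). The points $y$ become dense, so $\xi_1=b\,\xi_2$ on all of $\gamma$. Then $\xi_2\ne0$ on some subarc, where $b=\xi_1/\xi_2$ is smooth. This contradicts (I).

In case (III), $y$ is within $O(2^{-(n-i)})$ of the local $f_a$-stable leaf of the continuation of $y'$. This continuation is $y'+(a-a')Y+o(|a-a'|)$. The same argument gives
$$\xi_1-b\,\xi_2=\big(dv(Y)-b\,ds(Y)\big)\xi_3,$$
where $\xi_3$ is constant. If $\xi_3=0$, then $b$ is smooth on a subarc. If $\xi_3\ne0$, then $(\xi_1,\xi_2)/\xi_3$ are the normal components of the sum of $Y$ and a continuous section of $E^s$. By Lemma 2.5, both alternatives contradict (III). ∎

Fix an integer $l$ with $\mu^{-l}\le\eta/4$. Each interval in the Claim has a descendant $l$ levels below it that misses $Z$ and has relative length at least $\mu^{-l}/2$.

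Consider the points of $Z$ that lie in at least $r$ regular intervals whose levels are in $[i_0,m]$ and in one given residue class modulo $l$. By induction on $r$, they have measure at most $(1-\mu^{-l}/2)^r$. By (5.4), each point of $Z$ has this property for some residue class, with $r\ge(m/2-C(d)-i_0)/l$. Summing over the $l$ classes proves Proposition 4.1 in cases (I) and (III). ∎

## 6. Proof of Proposition 4.1 in case (II)

By Lemma 2.5(a), each successive template is either smooth on no arc or uniformly analytic. If the first alternative ever occurs, we are in case (I). So assume there are templates $b_1,b_2,\dots$ of all orders, each holomorphic and uniformly bounded on $|u|<1$. From now on $(u,v,s)$ denotes the order one chart. Along the stable leaves through the plaque,
$$v-\sum_{j\le K}b_j(u)s^j=O(s^{K+1})\qquad\text{for every }K.$$

**Lemma 6.1.** *There is $\sigma_*>0$ such that $\sum_jb_j(u)s^j$ converges uniformly in $x$, $|u|\le1/8$ and $|s|\le\sigma_*$.*

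We first show that this finishes the proof.

*Proof of Proposition 4.1.* The analytic function $\psi_x=v-\sum b_js^j$ depends continuously on $x$. It vanishes on the local stable leaves through the plaque near $x$. For fixed small $s$, the $u$-coordinates of these leaves cover an interval around $0$. So near $x$ the zero set of $\psi_x$ is exactly the union of these leaves.

Choose $\rho$ small, and rescale time as in Section 5. Let $x$ be the point $\varphi_{t'}z'$ for one partner $t'$, and let $\gamma=\varphi_{[0,1]}z$. By local product structure,
$$|\psi_x(\varphi_tz)|\le C2^{-n}\qquad(t\in Z).$$

We claim that $\sup_\gamma|\psi_x|\ge c(d)>0$ for large $n$. Otherwise a limit gives an arc on which some $\psi_x$ vanishes, and which meets the local stable leaf of $x$ at distance at least $d$ from $x$. Thus two distinct leaves in $\mathbb R^3$ have functions $G,G'$ that agree on an interval.

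At an endpoint of a maximal such interval, the two leaves contain points of one stable leaf. Iterate $f$ until these points are close. The function $\psi$ centered at one of them is analytic along the other leaf and vanishes on a one-sided neighborhood. So it vanishes on a full neighborhood, and the interval extends. Hence $G\equiv G'$, contrary to Lemma 2.4. This proves the claim.

The functions $\psi_x|_\gamma$ are thus uniformly analytic and have supremum at least $c(d)$. By Jensen's formula they have boundedly many zeros in a fixed complex neighborhood of $\gamma$. Factoring these out, we see that $\{|\psi_x|\le C2^{-n}\}\cap\gamma$ is covered by boundedly many arcs of exponentially small length. Since $h$ is Hölder, these arcs also take exponentially small flow time. ∎

**Sketch of the proof of Lemma 6.1.** We recover the series by polynomial interpolation through complexified stable leaves. Invariance under $f$ enlarges its domain in $u$, which makes the interpolation error small. We first need the interpolation nodes to stay apart.

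Write the complexified stable leaf through $(u,0,0)$, for real $|u|\le1/16$, as
$$s\mapsto(\tau(u,s),\beta(u,s),s),\qquad |s|\le\sigma_0.$$
It is holomorphic in $s$, and $|\tau-u|+|\beta|\le C|s|$.

**Lemma 6.2.** *For $\sigma_0$ small there are $c,C_0>0$ such that*
$$|\tau(u,s)-\tau(u',s)|\ge c|u-u'|^{C_0}\qquad(|s|\le\sigma_0).$$

*Proof.* Let $y,y'$ be the base points, and let $w,w'$ be the points of their complex leaves with the given $s$. Put $D=|w-w'|$. The points $f^iw,f^iw'$ are within $C\sigma_02^{-i}$ of $f^iy,f^iy'$. Iterating until $y,y'$ reach a fixed small distance gives
$$D\ge c|u-u'|^{C_0}.\tag{6.1}$$
It suffices to prove $|\tau(u,s)-\tau(u',s)|\ge cD$ for $D$ below a threshold independent of $\sigma_0$. Larger $D$ are handled by decreasing $\sigma_0$.

Put $n=\lfloor\kappa\log(1/D)\rfloor$. Choose $\kappa$ so small that $A^{3n}\le D^{-1/2}$ and, by (6.1), $A^n|u-u'|\to0$ as $D\to0$. Then choose $K$ so that $2^{K-1}>2A^2$ and $A^n2^{-Kn}=O(D^2)$.

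Let $\psi_i=v-\sum_{j<K}b_js^j$, taken in the chart of $x$ for $i=0$ and of $f^iy$ for $i\ge1$. By (2.3),
$$\psi_{i+1}\circ f=M_1\psi_i+M_2s^K,$$
with $|M_1|\ge A^{-1}$ at $f^iw$ if $\sigma_0$ is small. Differentiating at $f^iw$ gives
$$d\psi_{i+1}\circ Df=M_1\,d\psi_i+O\big((\sigma_02^{-i})^{K-1}\big).$$
Summing these errors, which are amplified by at most $A^{2i+1}$, we get
$$d(\psi_n\circ f^n)(w)=m_n\big(d\psi_0(w)+O(\sigma_0)\big),\qquad |m_n|\ge A^{-n}.$$

The function $\psi_n\circ f^n$ is $O(2^{-Kn})$ at both $w$ and $w'$. Its second derivative on the segment between them is $O(A^{2n})$. Taylor's formula yields
$$|d\psi_0(w)(w'-w)|\le C\sigma_0D+CD^{3/2}.$$
Since $w,w'$ have the same $s$-coordinate, their $v$-coordinates differ by at most $C\sigma_0D+CD^{3/2}$. So their $u$-coordinates differ by at least $cD$. ∎

*Proof of Lemma 6.1.* Let $\|b_j\|$ now denote the supremum over $x$ and complex $|u|\le1/8$. Fix $K\ge2$ and suppose that, for some small $\sigma$,
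$$\|b_j\|\le2^{-j}\sigma^{1-j}\qquad(2\le j\le K).\tag{6.2}$$
We show that if $\sigma\le\sigma_*$, with $\sigma_*$ independent of $K$, then (6.2) holds with $3^{-j}$ in place of $2^{-j}$. Since (6.2) holds for sufficiently small $\sigma$, continuity then gives it for $\sigma=\sigma_*$ and all $K$, proving the lemma.

*Enlarging the domain.* In the chart of $x$, consider the equation
$$v^--\sum_{j\le K}b_{j,x^-}(u^-)(s^-)^j=0.$$
For $|u|<1$ and $|v|,|s|\le c\sigma$ we have $|u^-|\le1/8$ and $|s^-|\le\sigma$. By (2.4) and (6.2), the left side equals
$$M_1(u)\big(v-b_{1,x}(u)s\big)+O\big((|v|+|s|)^2/\sigma\big),$$
with constants independent of $K$ and $\sigma$.

By Rouché's theorem, the equation has a holomorphic solution $v=P(u,s)$ on $|u|<1$, $|s|\le\kappa\sigma$, with $|P|\le\sigma$. Here $\kappa>0$ is independent of $K$ and $\sigma$. Both the left side and $v-P$ are $O(s^{K+1})$ along the stable leaves through the plaque. Therefore
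$$P\equiv\sum_{j\le K}b_{j,x}s^j\pmod{s^{K+1}}.$$

*Interpolation.* Take $m$ equally spaced points $u_i\in[-1/16,1/16]$. They satisfy $\prod_{l\ne i}|u_i-u_l|\ge c^m$. We may assume the nodes $\tau_i(s)=\tau(u_i,s)$ satisfy $|\tau_i|\le1/8$.

Let $Q(u,s)$ be the polynomial in $u$ of degree less than $m$ that takes the values $\beta(u_i,s)$ at these nodes. By Lemma 6.2 and Lagrange's formula, $Q$ is holomorphic in $s$ and
$$|Q|\le C_1^m\qquad(|u|\le1/8,\ |s|\le\sigma_0).$$
Let $\widehat Q$ interpolate $P(\cdot,s)$ at the same nodes. Then $Q\equiv\widehat Q\pmod{s^{K+1}}$. Hermite's remainder formula gives
$$|P-\widehat Q|\le2^{1-m}\sigma\qquad(|u|\le1/8,\ |s|\le\kappa\sigma).$$

For $2\le j\le K$, take $m=Mj$ with an integer $M$, and apply Cauchy's estimate in $s$ to $Q$ and to $P-\widehat Q$. Using $\sigma^{j-1}\le\sigma^{j/2}$, we obtain
$$\sigma^{j-1}\|b_j\|\le\big(C_1^M\sigma^{1/2}/\sigma_0\big)^j+2\big(2^{-M}/\kappa\big)^j.$$
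Choosing first $M$ large and then $\sigma_*$ small makes the right side at most $3^{-j}$. ∎

## 7. Appendix

We use three standard distortion facts.

- Along a center arc whose $n$-th image has length at most $\varepsilon$, the center derivative of $f^n$ varies by a bounded factor. This factor tends to $1$ as $\varepsilon\to0$.
- At two points at bounded distance on a stable leaf, the center derivatives of $f^n$, $n\ge0$, are uniformly comparable.
- Local strong unstable holonomies between center leaves are uniformly $C^1$ [PSW].

### 7.1. Crossings

Let $f$ be non-integrable. For every leaf there is $k\in\mathbb Z^3$ such that
$$D_k(t)=G(t-k^u)+k^c-G(t)$$
takes both signs. Indeed, the pairs $(k^u,k^c)$ are dense in $\mathbb R^2$. If no $D_k$ took both signs, then $G(t-r)-G(t)$ would be independent of $t$ for every $r$. So $G$ would be affine, hence constant by sublinearity, and $f$ would be integrable.

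By compactness, this crossing is uniform. There are $R,\varepsilon_0>0$ such that, within flow time $R$ of any point, some $D_k$ with $|k|\le R$ takes values above $\varepsilon_0$ and below $-\varepsilon_0$.

Apply this to a leaf of $f^{-n}\Lambda$, where $\Lambda\subset\mathbb T^3$ is nonempty, closed and $\varphi$-invariant. Given $\sigma>0$, for large $n$ the function $D_k$ takes the value $\sigma\mu_c^{-n}$. Applying $f^n$ and letting $n\to\infty$ gives:

**(7.1)** *For every $\sigma>0$, $\Lambda$ contains two points whose linear coordinates differ by $(0,\sigma,0)$.*

### 7.2. Proof of Lemma 2.3

If $f$ is integrable, $\varphi$ is minimal and the lemma is clear. Assume otherwise, and call the given set $\Lambda$.

For a center arc $J$ in a fiber, with distinct endpoints in $\Lambda$, let $\operatorname{gap}(J)$ be the greatest length of a component of $J\setminus\Lambda$, divided by $|J|$. By (7.1) there are arbitrarily short such arcs. Put $\alpha=\liminf_{|J|\to0}\operatorname{gap}(J)$, and choose $J_m$ realizing it.

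For large $m$, Section 7.1 shows that the leaf of the upper endpoint of $J_m$ crosses a bounded translate of the leaf of its lower endpoint. Sliding $J_m$ along $W^u$ for bounded times, we obtain two center arcs $J_m',J_m''$ in the same fiber. They have comparable lengths, and their gaps tend to $\alpha$. The top of $J'_m$ and the bottom of $J''_m$ lie at bounded distance on one stable leaf.

Fix a small $\varepsilon$. Iterate both arcs until one reaches length $\varepsilon$, and pass to a limit as $m\to\infty$. We get two adjacent center arcs with endpoints in $\Lambda$. Their lengths are of order $\varepsilon$ and within a factor $C$ of each other, where $C$ is independent of $\varepsilon$. Their gaps are at most $\alpha(1+o(1))$ as $\varepsilon\to0$. Their union has gap at most $\alpha(1+o(1))C/(C+1)$. Hence $\alpha=0$.

Now iterate the $J_m$ to a fixed length and pass to a limit. This gives a center arc contained in $\Lambda$. Its forward images become dense in their fibers, so $\Lambda$ contains a fiber. ∎

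### 7.3. Proof of Lemma 2.4

Suppose $f$ is not integrable. Use linear coordinates to add points of $\mathbb T^3$, and put
$$\Lambda_\tau=\{x:\varphi_t(x+\tau)=\varphi_t(x)+\tau\text{ for all }t\}.$$
The relation $x\in\Lambda_\tau$ is closed, and $L\Lambda_\tau=\Lambda_{L\tau}$. The set $H=\{\tau:\Lambda_\tau=\mathbb T^3\}$ is a closed $L$-invariant subgroup. It is proper, since otherwise every $G$ would be affine. It is therefore finite, because $L$ is irreducible. Also $\Lambda_{\tau+\tau'}=\Lambda_\tau$ for $\tau'\in H$.

By hypothesis, $\Lambda_{\tau_0}\neq\emptyset$ for some $\tau_0\ne0$ on the stable line of $L$. This point is not periodic, so $\tau_0\notin H$. Apply Lemma 2.3 with $Q$ the set of limit points of $L^{-n}\tau_0$, $n\to\infty$. It shows that $Q$ meets $H$.

The backward orbit of $\tau_0$ thus either stays eventually in a small neighborhood of $H$, or enters it for arbitrarily long stretches. In the second case take a limit of entry points. Either way, the orbit closure contains a point outside $H$ whose backward orbit stays near $H$. So
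$$\Lambda_w\ne\emptyset\quad\text{for some }w=(w^u,w^c,0)\ne0.$$

Let $\Lambda\subset\Lambda_w$ be $\varphi$-minimal. Each leaf of $\Lambda$ and its translate by $w$ are leaves in one center-unstable plane, so they coincide or are disjoint.

If they coincide, sublinearity forces $w^c=0$, and $G$ is periodic. Backward iterates then accumulate on a leaf with constant $G$, which is impossible. So they are disjoint. By compactness, they bound strips whose center widths are bounded above and below.

Holonomy along $W^u$ between two center cross-sections of such a strip has bounded distortion. To see this, iterate backward until the cross-sections are close, and use the distortion facts. Since their lengths are comparable, the derivative of the holonomy is bounded above and below.

By (7.1), some $x\in\Lambda$ has a point of $\Lambda$ inside its strip, at an arbitrarily small center distance $\varepsilon$. The orbit of $x$ is dense in $\Lambda$. So every point of $\Lambda$ has a point of $\Lambda$ on the same side of its center leaf, at distance between $\varepsilon/C$ and $C\varepsilon$. Thus $\Lambda$ is $C\varepsilon$-dense in a center half-leaf. Letting $\varepsilon\to0$ gives $\Lambda=\mathbb T^3$.

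Hence $w\in H$. But the points $L^{-n}w$ are nonzero and tend to $0$, so $H$ is infinite. This is a contradiction. ∎

### 7.4. Proof of Lemma 2.5

(a) Templates are uniformly bounded. By (2.4) and (2.5), for large $k$,
$$\|b_{fx}^{(k)}\|\le\tfrac12\|b_x^{(k)}\|+C_k$$
whenever $b_x$ is smooth. If $b$ is smooth on an arc, then after some iterations $b_y$ is smooth, with uniform bounds, for all $y$ in some compact arc $\gamma$.

Consider limits of points of $f^n\gamma$, $n\to\infty$, whose distance along the leaf from the endpoints tends to infinity. At any such limit $x$, the template is smooth and $\|b_x^{(k)}\|\le2C_k$. These limits form a nonempty closed set invariant under $f$ and $\varphi$. By Lemma 2.3, with $Q$ a point, this set is $\mathbb T^3$.

In the analytic case, subtract from $b_x$ its Taylor polynomial of degree $k-1$ at $0$. The remainder is uniformly $O(|u|^k)$. It satisfies (2.4) with a new $\eta$ that is holomorphic, uniformly bounded, and vanishes to order $k$ at $0$. Iterate this equation along the backward orbit of $x$. Since $|p(u)|\le|u|/2$, the resulting series converges to the remainder, and converges uniformly on the complex unit disc, as soon as $2^{-k}\|M\|<1$.

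(b) Let $Y+e$ be smooth modulo $E^u$ on an arc, where $e$ is a section of $E^s$. The normal components of $Y+f^n_*e$ satisfy a recursion of the form (2.4), with smooth matrix coefficients. They differ from those of $Y$ by terms that tend uniformly to zero. The argument in (a) applies.

(c) The bounds $C_k$ above are locally uniform in $f$, and the charts, $E^s$ and $Y$ depend continuously on $f$. The conclusion follows from the Arzelà–Ascoli theorem. ∎

### 7.5. Proof of Lemma 2.6

Let $o$ be a fixed point, and let $\lambda_s,\lambda_c,\lambda_u$ be the moduli of its multipliers. If $f$ reverses $W^u(o)$, the segment $[o,q]$ below means the closed arc of $W^u(o)$ between $f^{-1}q$ and $q$.

After a small perturbation, assume that $\log(\lambda_c/\lambda_s)/\log\lambda_u$ is not an integer. We may also assume that $E^s\oplus E^u$ is smooth along $W^u$, since otherwise there is nothing to prove.

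First we find $q\in W^u(o)\setminus\{o\}$ and a small ball $\mathcal B\ni q$ which the forward orbit of $fq$ avoids. Take $\mathcal B$ of radius $r$ around a point $q_0\in W^u(o)\setminus\{o\}$. This point is not periodic, so for small $r$ the visits of any orbit to the $20r$-ball around $q_0$ are far apart in time. Iterate the arc of length $r$ centered at $q_0$, shortening it to length $10r$ whenever it gets longer. Whenever it meets $\mathcal B$ again, it has length $10r$, and we replace it by a subarc of length $r$ outside $\mathcal B$. A point that survives all cuts is the required $q$. For small $r$, the arc $f^{-1}[o,q]$ misses $\overline{\mathcal B}$.

Let $\tilde f=f\circ\chi$, where $\chi$ is $C^\infty$-close to the identity, supported in $\mathcal B$, volume preserving, and fixes $q$. Choose it so that $D\chi(q)^{-1}E^s(q)\not\subset E^s\oplus E^u$.

The maps $f$ and $\tilde f$ have the same arc $[o,q]$ and the same bundles $E^u,E^{cu}$ along it. Their planes $E^s\oplus E^u$ differ at $q$. The difference of their order one templates satisfies the homogeneous form of (2.4). Its size at $f^{-n}q$ is therefore comparable to $(\lambda_s/\lambda_c)^n$, while $\operatorname{dist}(f^{-n}q,o)$ is comparable to $\lambda_u^{-n}$. A smooth function cannot vanish to a non-integer order. So $E^s\oplus E^u$ is not smooth along $W^u$ for $\tilde f$.

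For the assertion about $Y$, take any $q\in W^u(o)\setminus\{o\}$. Let $V$ be divergence free and supported in a very small ball around $fq$, with $V(fq)$ a unit center vector and $\|V\|$ bounded independently of the radius. The center component of $Y$ is
$$Y^c(q)=-\sum_{n\ge1}Df^{-n}V^c(f^nq).$$
The first term dominates when the ball is small, so $Y^c(q)\ne0$. On $[o,q]$ we have $V=0$. Hence $Y(o)=0$, and $|Y^c(f^{-n}q)|$ is comparable to $\lambda_c^{-n}$. Since $\lambda_c<\lambda_u$, the field $Y$ modulo $E^u$ is not Lipschitz at $o$ along $W^u(o)$. ∎
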